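\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\sat}{\mathrm{sat}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\rk}{rk}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}

\title[Polynomial coefficients and free actions]{Polynomial coefficients and free actions on products of arbitrarily many spheres}
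\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime. The rank conjecture predicts that $(\ZZ/p)^r$ acts freely on a product of $k$ spheres only if $r\le k$. We prove it for any number of odd-dimensional spheres whose dimensions differ by a factor less than two, provided that fewer than $p/2$ dimensions occur and that an explicit interval contains no number $2p^j$. The last two conditions hold whenever $p$ exceeds the largest dimension. The action on homology is arbitrary. The proof uses the multiplicative filtration of the functions on the group by polynomial degree as a system of coefficients for equivariant cohomology.
\end{abstract}
\maketitle

\section{Introduction}

According to Carlsson's conjecture \cite[Conjecture~I.3]{carlsson1986}, the mod $p$ Betti numbers of a nonempty, finite, free $(\ZZ/p)^r$-CW complex add up to at least $2^r$. Its motivating special case is the \emph{rank conjecture}: if $(\ZZ/p)^r$ acts freely on a product of $k$ spheres, then $r\le k$. VandeBogert \cite{vandebogert} recently proved both conjectures for $p=2$ by establishing the corresponding statement for chain complexes. For odd $p$ that statement is false by work of Iyengar and Walker \cite{iyengarwalker}. R\"uping and Stephan \cite{ruepingstephan} used cup products to show that these counterexamples do not come from spaces, and they raised the hope that multiplicative structure could lead to better bounds.

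We use their multiplicative filtration to prove the rank conjecture at odd primes in a range of dimensions that puts no restriction on the number of factors.

\begin{definition}\label{def:admissible}
Let $p$ be an odd prime. A list of positive odd integers $n_1,\dots,n_k$ with minimum $m$, maximum $M$ and $t$ distinct values is \emph{admissible} if
\begin{enumerate}[label=(\roman*)]
\item\label{adm1} $M<2m$,
\item\label{adm2} $2t<p$, and
\item\label{adm3} there is no $j\ge 0$ with $m-\frac{M-m}{p-1}\le 2p^j<M$.
\end{enumerate}
\end{definition}

\begin{thmx}[Theorem~\ref{thm:rank}]\label{mthm:A}
Let $p$ be an odd prime and let $X$ be a finite-dimensional, free $(\ZZ/p)^r$-CW complex such that $H^*(X;\ZZ_{(p)})$ is an exterior algebra on generators of admissible degrees $n_1,\dots,n_k$. Then $r\le k$. In particular, this holds if $X\simeq S^{n_1}\times\dots\times S^{n_k}$.
\end{thmx}

The bound is attained by the product of the standard linear actions. Admissibility depends only on which dimensions occur and not on how often. If $M<2m$, it holds for every prime $p\ge (M+5)/2$. More generally, it holds whenever $M<2m$, $M-m\le p-3$ and no number $2p^j$ lies between $m$ and $M$. For instance, the rank conjecture is true for $(S^3)^a\times(S^5)^b$ for all $a$, $b$ and all $p\ge5$. One may also add any number of circles; see Corollary~\ref{cor:circles}.

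Theorem~\ref{mthm:A} falls short of the full rank conjecture at odd primes, and we do not prove Carlsson's conjecture. We explain in Remark~\ref{rem:limits} where each of the three conditions is needed.

For products of simply connected spheres of unequal dimensions at odd primes, the earlier results that we know of all limit the number of factors in terms of $p$ or of the dimensions. The case of two spheres goes back to Heller \cite{heller}.

In \cite{carlsson1982}, Carlsson proved the rank conjecture for spheres of equal dimension when the action on homology is trivial. Browder gave a second proof in \cite{browder}. Adem and Browder removed the assumption on the action for odd $p$ in \cite{adembrowder}. For odd-dimensional spheres, this is the case $t=1$ of Theorem~\ref{mthm:A}.

In \cite{hanke}, Hanke proved the conjecture for $p>3\dim X$ by means of tame homotopy theory. His hypothesis involves the sum of the $n_i$, whereas ours involves only their values.

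In \cite{okutanyalcin}, Okutan and Yal\c{c}{\i}n proved the conjecture when the dimensions are large compared to their differences. How large they have to be depends on $k$.

In \cite{vandebogert}, VandeBogert announced joint work with Walker which gives the inequality $r\le k(p-1)/\log_2p$ for free simplicial actions.

Our strategy is modeled on Carlsson's. For spheres of equal dimension, the generators of $H^*(X)$ transgress to $k$ classes in $H^*(BG)$. These generate an ideal that is closed under Steenrod operations, and a theorem of Serre produces a subgroup on which they vanish. For unequal dimensions, the differential of a generator can be a combination of other generators with coefficients of odd degree in $H^*(BG)$. Then there is no evident transgression. As in \cite{hanke}, one would like to set the exterior generators of $H^*(BG;\FF_p)$ equal to zero. This is impossible on the cochain level, because the polynomial generators are $p$-fold Massey products of the exterior ones.

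We do it approximately instead, by taking coefficients in the module $F^w$ of polynomial functions of degree at most $w$ on $G$. These modules form the filtration of \cite{ruepingstephan}. Raising $w$ by one kills the exterior classes, and the polynomial classes survive as long as $w\le p-2$. Products of $p-1$ cochains exceed this bound. A version of the filtration adapted to a point of the cohomology variety raises it to order $p^2$, which suffices. The outcome is the following description of the elements that have fixed points. It does not assume that the action is free.

\begin{thmx}[Theorem~\ref{thm:equations}]\label{mthm:B}
Let $X$ be a finite-dimensional $G$-CW complex for $G=(\ZZ/p)^r$ such that $H^*(X;\ZZ_{(p)})$ is an exterior algebra on generators of admissible degrees $n_1,\dots,n_k$ and carries the trivial action. Then there are homogeneous polynomials $f_1,\dots,f_k$ on $G=\FF_p^r$, of polynomial degrees $(n_i+1)/2$, with the following properties.
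\begin{enumerate}[leftmargin=*]
\item An element $g\in G$ has a fixed point in $X$ if and only if $f_i(g)=0$ for all $i$.
\item The common zeros of the $f_i$ in $\overline{\FF}_p^{\,r}$ form a union of linear subspaces defined over $\FF_p$.
\end{enumerate}
In particular, $G$ has a subgroup of rank at least $r-k$ each of whose elements has a fixed point.
\end{thmx}

Section~\ref{sec:conv} fixes notation. In Section~\ref{sec:filtration} we compute the effect of the filtration on group cohomology, and in Section~\ref{sec:steenrod} we show that the classes it kills are closed under Steenrod operations. Section~\ref{sec:shifted} introduces the adapted filtration and uses shifted subgroups to detect polynomial classes. Theorem~\ref{mthm:B} is proved in Section~\ref{sec:equations}. In Section~\ref{sec:free} we deal with nontrivial actions on cohomology by the method of Adem and Browder and deduce Theorem~\ref{mthm:A}.

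\section{Conventions and formulas for group cohomology}\label{sec:conv}

Throughout, $p$ is an odd prime and $G$ is an elementary abelian $p$-group with basis $g_1,\dots,g_r$, where $r\ge1$. For a commutative $\FF_p$-algebra $A$, we work in the derived category of $AG$-modules, graded cohomologically. Tensor products are derived over $A$ and carry the diagonal action. We write $H^n(G;N)=\Hom(A,N[n])$.

Most of our complexes $N$ come with a \emph{unit} $1\colon A\to N$, and we give a tensor product the tensor product of the units. A map is \emph{unital} if it preserves units. A class $h\in H^*(G;A)$ \emph{dies in} $N$ if $h\cdot1=0$ in $H^*(G;N)$.

The truncated logarithms
\[
\theta_i=\sum_{n=1}^{p-1}\frac{(-1)^{n-1}}{n}(g_i-1)^n
\]
identify $AG$ with $A[\theta_1,\dots,\theta_r]/(\theta_1^p,\dots,\theta_r^p)$. The tensor product of the periodic resolutions of the $r$ factors shows that the cohomology of an $AG$-module $N$ is computed by the complex
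\begin{equation}\label{eq:complex}
N\otimes\Lambda(a_1,\dots,a_r)\otimes A[x_1,\dots,x_r],\qquad
d=\sum_i\theta_i\,a_i+\sum_i\theta_i^{p-1}x_i\frac{\partial}{\partial a_i},
\end{equation}
with $|a_i|=1$ and $|x_i|=2$. The class $x_i$ is the Bockstein of $a_i$ up to a sign that does not depend on $i$. It acts on cohomology by the evident multiplication.

We set $S=\FF_p[x_1,\dots,x_r]\subset H^*(G;\FF_p)$ and $S_A=A\otimes S$. From now on, degrees of polynomials in $S$ are cohomological degrees. We regard elements of $S$ as polynomial functions on $G=\FF_p^r$. A class $f\in S$ of degree $2n$ restricts on a cyclic subgroup $\langle g\rangle$ to $f(g)x^n$, where $x$ is the corresponding generator of $H^2(\langle g\rangle;\FF_p)$. The subring $S$ is closed under the reduced powers $P^i$.

\begin{theorem}[{Serre \cite[\S2]{serre}}]\label{thm:serre}
If a proper homogeneous ideal of $S$ is closed under all $P^i$, then its zero set in $\overline{\FF}_p^{\,r}$ is a union of linear subspaces defined over $\FF_p$.
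\end{theorem}

\section{The filtration and its cohomology}\label{sec:filtration}

Let $G$ act on the polynomial ring $A[y_1,\dots,y_r]$ by translation, so that $g_i$ sends $y_i$ to $y_i+1$ and fixes the other variables.

\begin{definition}
Let $F^w\subset\FF_p[y_1,\dots,y_r]$ be the submodule of polynomials of degree at most $w$. If $U$ is a direct summand of the module of linear forms in $A[y_1,\dots,y_r]$, let $F_U^w$ be the submodule of polynomials of degree at most $w$ in the elements of $U$. The unit of these modules is the constant polynomial $1$.
\end{definition}

For $w\le p-1$, evaluation on $G$ identifies $F^w$ with the $w$-th step of the filtration of the functions on $G$ by powers of the augmentation ideal from \cite[Sections~3 and~5]{ruepingstephan}. Multiplication of polynomials gives unital, equivariant maps $F^w\otimes F^{w'}\to F^{w+w'}$.

Taylor's formula expresses $g_i$ as the sum $\sum_{n\ge0}\partial_i^{(n)}$ of the divided partial derivatives. Modulo the ideal spanned by the $\partial_i^{(n)}$ with $n\ge p$, this is the truncated exponential of $\partial_i$. Hence there are constants $c_n\in\FF_p$ such that
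\begin{equation}\label{eq:log}
\theta_i=\partial_i+\sum_{n\ge p}c_n\partial_i^{(n)}
\end{equation}
as operators on polynomials. This turns \eqref{eq:complex} into a de Rham complex, and the following result is its Poincar\'e lemma.

\begin{lemma}\label{lem:poincare}
Let $0\le w\le p-3$, and let $U$ be spanned by all, or by all but one, of the elements of a basis of the linear forms over $A$.
\begin{enumerate}[leftmargin=*]
\item\label{poinc1} $H^*(G;F_U^w)$ is a free $S_A$-module.
\item\label{poinc2} Every class of even degree in $H^*(G;F_U^w)$ maps to a class $h\cdot1$ in $H^*(G;F_U^{w+1})$ with $h\in S_A$.
\item\label{poinc3} If $U$ contains all linear forms, then every class of odd degree in $H^*(G;F_U^w)$ maps to zero in $H^*(G;F_U^{w+1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
On polynomials of degree at most $p-2$, we have $\theta_i=\partial_i$ and $\theta_i^{p-1}=0$. For $N=F_U^w$ and $N=F_U^{w+1}$, the complex \eqref{eq:complex} is therefore $S_A$ tensored with the complex of differential forms with coefficients in $N$, where $a_i=dy_i$. Write these forms in the given basis $y'_1,\dots,y'_r$. Then the complex of forms is obtained by base change from $\FF_p$, which proves \eqref{poinc1}.

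Grade the forms by multidegree in the variables that span $U$, giving both $y'_i$ and $dy'_i$ degree one in the $i$-th coordinate. The differential preserves this grading. Consider a closed form with coefficients in $F_U^w$ whose multidegree has a nonzero coordinate $e_i$. Then $1\le e_i\le w+1<p$. By Cartan's formula, contraction with $e_i^{-1}y'_i\,\partial/\partial y'_i$ gives a primitive, and its coefficients lie in $F_U^{w+1}$. The forms of multidegree zero are spanned by $1$ and, if $U$ omits a basis element, by the differential of that element. This proves \eqref{poinc2} and \eqref{poinc3}.
\end{proof}

\section{Compatibility with Steenrod operations}\label{sec:steenrod}

Steenrod operations do not act on cohomology with arbitrary local coefficients. Nevertheless, we will show that the classes which die after tensoring with $F^w$ are closed under the reduced powers.

Let $G'=G\times C_p$ and let $z\in H^2(C_p;\FF_p)$ be a generator. In this section we write $F^w(G)$, $F^w(C_p)$ and $F^w(G')$ to distinguish the filtrations of the three groups. For a complex $N$ of $\FF_pG$-modules, $G'$ acts on $N^{\otimes p}$ with $G$ acting diagonally and $C_p$ permuting the factors. The next lemma rests on the familiar fact that $N\mapsto N^{\otimes p}$ is exact up to induced modules; compare \cite[Proposition~III.1.1]{nikolausscholze} and \cite{vandebogert}.

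\begin{lemma}\label{lem:frobenius}
For $0\le w\le p-2$, there are an integer $e\ge0$ and a map
\[
F^w(G)^{\otimes p}\longrightarrow F^w(G')[2e]
\]
in the derived category of $\FF_pG'$-modules whose composite with the unit is $z^e\cdot1$.
\end{lemma}

\begin{proof}
Write $N_w=F^w(G)^{\otimes p}$. For $w=0$ we take the identity. Suppose that $w\ge1$ and that $\varphi\colon N_{w-1}\to F^{w-1}(G')[2e]$ has been constructed. Its composite with the connecting map of $N_{w-1}\subset N_w$ is a class
\[
o\in\Ext^{2e+1}_{G'}(W,F^{w-1}(G')),\qquad W=N_w/N_{w-1}.
\]

Filter $W$ by the number of tensor factors that lie in $F^{w-1}(G)$. The top quotient is $(F^w(G)/F^{w-1}(G))^{\otimes p}$. All other quotients are induced from $G$, because $C_p$ permutes the nonempty proper subsets of the $p$ factors freely. The group $G$ acts trivially on the top quotient. As a $C_p$-module, that quotient is a permutation module, so it is the sum of a trivial module and a module induced from $G$. Thus there is a submodule $W'\subset W$ which is filtered by modules induced from $G$ and for which $W/W'$ is trivial.

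Since $z$ restricts to zero on $G$, some power $z^b$ annihilates $\Ext^*_{G'}(W',F^{w-1}(G'))$. Hence $z^bo$ comes from $\Ext^{2e+2b+1}_{G'}(W/W',F^{w-1}(G'))$. This group is a sum of copies of an odd cohomology group of $F^{w-1}(G')$. By Lemma~\ref{lem:poincare}\eqref{poinc3} for $G'$, it maps to zero when we enlarge the coefficients to $F^w(G')$. So the composite of $z^b\varphi$ with the inclusion into $F^w(G')$ extends over $N_w$.
\end{proof}

\begin{proposition}\label{prop:steenrod}
Let $X$ be a $G$-CW complex with finite-dimensional total mod $p$ homology, let $C=C^*(X;\FF_p)$, and let $0\le w\le p-2$. If a homogeneous class $f\in S$ dies in $C\otimes F^w$, then so does $P^if$ for every $i$.
\end{proposition}

\begin{proof}
Let $2n$ be the degree of $f$. The functor $N\mapsto N^{\otimes p}$ preserves quasi-isomorphisms and the zero object. So it passes to derived categories and takes zero maps to zero maps. It takes $f\colon\FF_p[-2n]\to\FF_p$ to the Steenrod power of $f$. As the Bockstein vanishes on $S$, this is the class
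\[
f^{\otimes p}=\sum_i\pm\,P^i(f)\,z^{(n-i)(p-1)}\in H^{2np}(G';\FF_p);
\]
see \cite[Chapter~VII]{steenrodepstein}. Therefore $f^{\otimes p}$ dies in $C^{\otimes p}\otimes F^w(G)^{\otimes p}$.

The shuffle map is equivariant for permutations, so $C^{\otimes p}\simeq C^*(X^p;\FF_p)$ over $G'$. The diagonal of $X$ then gives a unital map $C^{\otimes p}\to C$, where $C_p$ acts trivially on the target. We combine it with Lemma~\ref{lem:frobenius} and the inclusion $F^w(G')\subset F^w(G)\otimes F^w(C_p)$. It follows that $z^ef^{\otimes p}$ maps to zero in
\[
H^*(G';C\otimes F^w(G)\otimes F^w(C_p))=H^*(G;C\otimes F^w(G))\otimes H^*(C_p;F^w(C_p)).
\]
The norm of $C_p$ acts as zero on $F^w(C_p)$ because $w\le p-2$. Hence all powers of $z$ are nonzero in the second factor. Comparing coefficients shows that every $P^if$ is zero in the first factor.
\end{proof}

\section{Shifted subgroups and the adapted filtration}\label{sec:shifted}

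In this section we fix a commutative $\FF_p$-algebra $A$ and a vector $\mu\in A^r$ with an invertible coordinate $\mu_l$. We put $\lambda=(\mu_1^p,\dots,\mu_r^p)$. The goal is a criterion for a polynomial to vanish at $\lambda$.

\begin{definition}\label{def:adapted}
Let $U$ be the module of linear forms that vanish on $\mu$. It has the basis $y_i-\mu_i\mu_l^{-1}y_l$ for $i\neq l$. Grade $A[y_1,\dots,y_r]$ by giving these $r-1$ variables \emph{weight} $1$ and giving $y_l$ weight $p$. Let $W$ be the submodule spanned by the monomials of weight less than $p(p-1)$.
\end{definition}

Translations do not raise weights, so $W$ is an $AG$-module. The elements of $F_U^w$ have weight at most $w$, and those of $F^w$ have weight at most $pw$.

The element $u=\sum_i\mu_i\theta_i$ satisfies $u^p=0$. It defines a map from $B=A[u]/(u^p)$ to $AG$, a shifted subgroup in the sense of \cite{carlson1983}. Comparing periodic resolutions shows that $x_i$ restricts to $\lambda_ix$, where $x$ is the periodicity class in $\Ext^2_B(A,A)$. So a class $h\in S_A$ of degree $2n$ restricts to $h(\lambda)x^n$.

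\begin{lemma}\label{lem:weight}
The element $u^{p-1}$ acts as zero on $W$.
\end{lemma}

\begin{proof}
By \eqref{eq:log}, $u$ is the derivation $\sum_i\mu_i\partial_i$ plus a combination of operators $\partial_i^{(n)}$ with $n\ge p$. The derivation annihilates $U$ and sends $y_l$ to a constant, so it lowers weights by $p$. The operator $\partial_i^{(n)}$ takes a product of linear forms to a combination of products from which $n$ factors have been removed. So it lowers weights by at least $n$. Hence $u^{p-1}$ lowers weights by at least $p(p-1)$.
\end{proof}

Restriction to $B$ does not respect tensor products. We get around this with the following observation of Carlson and Iyengar \cite{carlsoniyengar}. We include a proof since we need it for complexes, over a ring, and in the coordinates $\theta_i$.

\begin{lemma}\label{lem:hopf}
Let $\zeta\in S_A$ have degree two and satisfy $\zeta(\lambda)=0$. For every complex $N$ of $AG$-modules, the map $\zeta\otimes N\colon N[-2]\to N$ restricts to zero in the derived category of $B$.
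\end{lemma}

\begin{proof}
Consider the second coproduct on $AG$ for which all $\theta_i$ are primitive. For this coproduct $B\to AG$ is a map of Hopf algebras and $\zeta$ restricts to zero, so the assertion is clear. It thus suffices to show that the map $x_i\otimes N$ is the same for both coproducts.

Write $g=g_i$ and $\theta=\theta_i$, and regard $R=A\langle g\rangle$ as a quotient of $AG$. For $\delta=g-1$ and for $\delta=\theta$, we have an extension
\[
0\to A\xrightarrow{\delta^{p-1}}R\xrightarrow{\ \delta\ }R\to A\to0 .
\]
Tensor the first one with $N$ using the group coproduct, and the second one using the primitive coproduct. By the tensor identity, both results take the form
\[
0\to N\xrightarrow{\delta^{p-1}(1\otimes-)}R\otimes_AN\xrightarrow{\ \delta\ }R\otimes_AN\to N\to0 .
\]
Here $g$ acts on the factor $R$, the other generators of $G$ act on $N$, and the last map is the action. The element $\delta$ is now $\delta_1=g\otimes g^{-1}-1$ in the first case and $\delta_2=\theta\otimes1-1\otimes\theta$ in the second.

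We have $\delta_2=v\delta_1$ for an element $v\in\FF_p\langle g\rangle\otimes\FF_p\langle g\rangle$ of augmentation one. Then $v^p=1$, and so $v\delta_2^{p-1}=\delta_1^{p-1}$. Multiplication by $v$ on the left copy of $R\otimes_AN$ and the identity on all other terms therefore give an isomorphism of the two extensions. The case $N=A$ shows that both original extensions represent $x_i$, and the general case proves the claim.
\end{proof}

\begin{definition}
For $i\neq l$, let $\zeta_i=x_i-\lambda_i\lambda_l^{-1}x_l$. The \emph{Koszul object} of $\lambda$ is
\[
K=\bigotimes_{i\neq l}\Cone\bigl(\zeta_i\colon A[-2]\to A\bigr),
\]
with its evident unit.
\end{definition}

The $\zeta_i$ form a regular sequence in $S_A$. A homogeneous polynomial that vanishes at $\lambda$ lies in the ideal they generate, and hence dies in $K$. The next result is a converse that tolerates additional coefficients.

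\begin{proposition}\label{prop:detect}
If a homogeneous class $h\in S_A$ dies in $K^{\otimes s}\otimes W$ for some $s\ge0$, then $h(\lambda)=0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:hopf}, the map $N\to\Cone(\zeta_i)\otimes N$ becomes a split monomorphism over $B$ for every $N$. So $W\to K^{\otimes s}\otimes W$ becomes a split monomorphism as well. If $h$ has degree $2n$, it follows that $h(\lambda)x^n$ maps to zero in $\Ext^{2n}_B(A,W)$. By Lemma~\ref{lem:weight}, this group is the kernel of $u$ on $W$, and the class in question is the constant polynomial $h(\lambda)$.
\end{proof}

\section{Equations for the elements with fixed points}\label{sec:equations}

In this section, $X$ is a finite-dimensional $G$-CW complex such that $H^*(X;\ZZ_{(p)})$ is an exterior algebra on generators of admissible degrees, with trivial $G$-action. Let $m=m_1<\dots<m_t=M$ be the distinct degrees of the generators. Note that $t\le (p-1)/2\le p-2$.

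Let $C=C^*(X;\FF_p)$ and $V_j=H^{m_j}(X;\FF_p)$, and let $V$ be the sum of the $V_j$. We consider the truncations $T_0=\FF_p$ and $T_j=\tau^{\le m_j}C$, and we write $T=T_t$. Since $M<2m$, the cohomology of $T$ is $\FF_p\oplus V$. There are exact triangles
\begin{equation}\label{eq:triangle}
V_j[-m_j-1]\xrightarrow{\ \kappa\ }T_{j-1}\longrightarrow T_j\longrightarrow V_j[-m_j].
\end{equation}
So each $v\in V_j$ determines a class $\kappa(v)\in H^{m_j+1}(G;T_{j-1})$ of even degree.

\begin{definition}\label{def:system}
A \emph{system of equations} for $X$ is a linear map $f\colon V\to S$ such that, for all $j$ and all $v\in V_j$, the class $f(v)$ has degree $m_j+1$ and
\[
\kappa(v)=f(v)\cdot1\qquad\text{in }H^{m_j+1}(G;T_{j-1}\otimes F^j).
\]
\end{definition}

\begin{lemma}\label{lem:exist}
A system of equations exists. For every such system, all the classes $f(v)$ die in $C\otimes F^t$.
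\end{lemma}

\begin{proof}
Let $1\le i\le t$ and $w\le p-3$. A class of even degree in $H^*(G;T_i\otimes F^w)$ projects to an element of $V_i\otimes H^*(G;F^w)$ whose second factor has odd degree. This element vanishes over $F^{w+1}$ by Lemma~\ref{lem:poincare}\eqref{poinc3}. So over $F^{w+1}$ the class comes from $H^*(G;T_{i-1}\otimes F^{w+1})$.

Applying this $j-1$ times to $\kappa(v)$, we see that over $F^{j-1}$ it comes from a class of even degree in $H^*(G;F^{j-1})$. By Lemma~\ref{lem:poincare}\eqref{poinc2}, that class becomes a polynomial over $F^j$. We define $f$ in this way on a basis. The last assertion holds because $\kappa(v)$ vanishes in $H^*(G;T_j)$.
\end{proof}

We fix a system of equations, and we let $J\subset S$ be the ideal generated by its values. Its saturation $J^{\sat}$ consists of the $h\in S$ such that for every $l$ some multiple $x_l^nh$ lies in $J$. We will prove that $J^{\sat}$ is closed under Steenrod operations. The first step is to split off the unit of $T$ at a zero of $J$.

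\begin{lemma}\label{lem:retraction}
Let $A$, $\lambda$, $U$ and $K$ be as in Section~\ref{sec:shifted}, and suppose that all elements of $J$ vanish at $\lambda$. Then there is a unital map $\varepsilon\colon A\otimes T\to K\otimes F_U^t$.
\end{lemma}

\begin{proof}
We construct unital maps $\varepsilon_j\colon A\otimes T_j\to K\otimes F_U^j$ by induction, starting with the unit of $K$. Suppose that $\varepsilon_{j-1}$ is given. By \eqref{eq:triangle}, we have to show for all $v\in V_j$ that the class $\varepsilon_{j-1}\kappa(v)\in H^*(G;K\otimes F_U^{j-1})$ maps to zero in $H^*(G;K\otimes F_U^j)$.

The $\zeta_i$ form a regular sequence on $H^*(G;F_U^{j-1})$ by Lemma~\ref{lem:poincare}\eqref{poinc1}. Hence $H^*(G;F_U^{j-1})$ surjects onto $H^*(G;K\otimes F_U^{j-1})$. Since $\kappa(v)$ has even degree, Lemma~\ref{lem:poincare}\eqref{poinc2} provides a homogeneous $h\in S_A$ with
\[
\varepsilon_{j-1}\kappa(v)=h\cdot1\qquad\text{in }H^*(G;K\otimes F_U^j).
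\]
By Definition~\ref{def:system}, the difference $h-f(v)$ dies in $K\otimes F_U^j\otimes F^j$. Multiplication maps $F_U^j\otimes F^j$ to polynomials of weight at most
\[
j(p+1)\le\tfrac12(p-1)(p+1)<p(p-1).
\]
So $h-f(v)$ dies in $K\otimes W$. Proposition~\ref{prop:detect} yields $h(\lambda)=f(v)(\lambda)=0$. Therefore $h$ dies in $K$, as required.
\end{proof}

The cup product extends this splitting to products of fewer than $p$ generators.

\begin{proposition}\label{prop:lowdegree}
If a homogeneous class $h\in S$ of degree at most $pm$ dies in $C\otimes F^t$, then $h\in J^{\sat}$.
\end{proposition}

\begin{proof}
Let $L$ be the summand of $T^{\otimes(p-1)}$ cut out by the symmetrizing idempotent of the symmetric group $\Sigma_{p-1}$. The unit of $T^{\otimes(p-1)}$ factors through $L$. The cup product gives a unital map $L\to C$. On cohomology, it identifies the graded symmetric power of $\FF_p\oplus V$ of exponent $p-1$ with the subspace $\Lambda^{\le p-1}V$ of $H^*(X;\FF_p)=\Lambda V$.

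The cone $Q$ of this map thus has cohomology $\Lambda^{\ge p}V$, which lies in degrees at least $pm$. Hence $H^{n}(G;Q\otimes F^t)=0$ for $n<pm$. It follows that $h$ already dies in $L\otimes F^t$, and so it dies in $T^{\otimes(p-1)}\otimes F^t$.

Fix an index $l$. With indeterminates $\mu_1,\dots,\mu_r$ and $\lambda=(\mu_1^p,\dots,\mu_r^p)$, put
\[
A=\FF_p[\mu_1,\dots,\mu_r,\mu_l^{-1}]\big/\bigl(f(v)(\lambda):v\in V\bigr).
\]
Applying the $(p-1)$-st tensor power of the map $\varepsilon$ of Lemma~\ref{lem:retraction}, we see that $h$ dies in
\[
K^{\otimes(p-1)}\otimes(F_U^t)^{\otimes(p-1)}\otimes F^t .
\]
Multiplication maps the polynomial factors to polynomials of weight at most
\[
(p-1)t+pt\le\tfrac12(2p-1)(p-1)<p(p-1).
\]
So $h$ dies in $K^{\otimes(p-1)}\otimes W$, and $h(\lambda)=0$ in $A$ by Proposition~\ref{prop:detect}. The map $S[x_l^{-1}]\to\FF_p[\mu_1,\dots,\mu_r,\mu_l^{-1}]$ sending $x_i$ to $\mu_i^p$ is faithfully flat. Hence $h\in J\cdot S[x_l^{-1}]$. As $l$ was arbitrary, $h\in J^{\sat}$.
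\end{proof}

\begin{corollary}\label{cor:closed}
The ideal $J^{\sat}$ is closed under all reduced powers $P^i$.
\end{corollary}

\begin{proof}
We first show that $P^qf(v)\in J^{\sat}$ if $v\in V_j$ and $q$ is a power of $p$. If $2q\ge m_j+1$, then $P^qf(v)$ is $f(v)^p$ or zero. Otherwise $2q<M$, and condition~\ref{adm3} gives $2q(p-1)<pm-M$. So the degree of $P^qf(v)$ is at most
\[
M+1+2q(p-1)\le pm .
\]
This class dies in $C\otimes F^t$ by Lemma~\ref{lem:exist} and Proposition~\ref{prop:steenrod}. It lies in $J^{\sat}$ by Proposition~\ref{prop:lowdegree}.

Now we prove $P^iJ^{\sat}\subset J^{\sat}$ by induction on $i$. If $i\ge1$ is not a power of $p$, then the Adem relations express $P^i$ through composites of lower reduced powers, and we are done. If $i$ is a power of $p$, then the first paragraph, the induction hypothesis and the Cartan formula show that $P^iJ\subset J^{\sat}$. Given $h\in J^{\sat}$, choose a power $n>i$ of $p$ such that $x_l^nh\in J$ for all $l$. Then $x_l^nP^ih=P^i(x_l^nh)$ lies in $J^{\sat}$ for all $l$, and hence so does $P^ih$.
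\end{proof}

It remains to interpret the rational zeros of $J$. This is where integral coefficients enter.

\begin{proposition}\label{prop:fixed}
An element $g\in G$ has a fixed point in $X$ if and only if $f(v)(g)=0$ for all $v\in V$.
\end{proposition}

\begin{proof}
We may assume that $H=\langle g\rangle$ has order $p$. The norm of $H$ acts as zero on $F^w$ for $w\le p-2$. So no power of the generator $x\in H^2(H;\FF_p)$ dies in $F^w$.

A fixed point gives a unital map $C\to\FF_p$ over $H$. By Lemma~\ref{lem:exist}, the restriction of $f(v)$ to $H$ then dies in $F^t$. Hence $f(v)(g)=0$.

Conversely, suppose that all $f(v)$ vanish at $g$. Let $\widetilde T_j=\tau^{\le m_j}C^*(X;\ZZ_{(p)})$ and $\widetilde T_0=\ZZ_{(p)}$. These complexes reduce modulo $p$ to the $T_j$, because the cohomology of $X$ is torsion-free. We show by induction that over $H$ each $\widetilde T_j$ splits as the sum of its shifted cohomology groups.

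Assume this for $\widetilde T_{j-1}$, and let $\tilde v\in H^{m_j}(X;\ZZ_{(p)})$ have reduction $v$. The odd cohomology of $H$ with coefficients in $\ZZ_{(p)}$ vanishes. So the attaching class of $\tilde v$ lies in
\[
H^{m_j+1}(H;\widetilde T_{j-1})=H^{m_j+1}(H;\ZZ_{(p)})\cong H^{m_j+1}(H;\FF_p).
\]
Its reduction $\kappa(v)$ is therefore a multiple $c\,x^{(m_j+1)/2}\cdot1$, and the attaching class vanishes if $c=0$. Since $f(v)(g)=0$, Definition~\ref{def:system} shows that $\kappa(v)$ vanishes in $H^*(H;T_{j-1}\otimes F^j)$. The splitting provides a unital map $T_{j-1}\to\FF_p$ over $H$. So $c\,x^{(m_j+1)/2}$ dies in $F^j$, which forces $c=0$. This completes the induction.

Thus all generators of $H^*(X;\FF_p)$ extend to the Borel cohomology $H^*_H(X;\FF_p)$. By the Leray--Hirsch theorem, this ring is nonzero in arbitrarily high degrees. As $X$ is finite-dimensional, $H$ does not act freely, and so $g$ has a fixed point.
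\end{proof}

The following statement contains Theorem~\ref{mthm:B}; take for $f_1,\dots,f_k$ the values of $f$ on a homogeneous basis of $V$.

\begin{theorem}\label{thm:equations}
Let $f$ be any system of equations for $X$ and let $J$ be the ideal generated by its values. The zero set of $J$ in $\overline{\FF}_p^{\,r}$ is a union of linear subspaces defined over $\FF_p$. Its $\FF_p$-rational points are the elements of $G$ that have a fixed point. If $J$ can be generated by $s$ homogeneous elements, then $G$ has a subgroup of rank at least $r-s$ each of whose elements has a fixed point.
\end{theorem}

\begin{proof}
The first assertion is trivial if the zero set is the origin. Otherwise $J^{\sat}$ is a proper ideal with the same zero set, and we apply Corollary~\ref{cor:closed} and Theorem~\ref{thm:serre}. The second assertion is Proposition~\ref{prop:fixed}. By Krull's height theorem, the zero set has dimension at least $r-s$. So one of the finitely many rational subspaces has dimension at least $r-s$, and its rational points form the desired subgroup.
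\end{proof}

\section{Free actions}\label{sec:free}

We now allow $G$ to act nontrivially on cohomology. We use the following count for lattices in the same way as Adem and Browder \cite{adembrowder}.

\begin{lemma}\label{lem:lattice}
Let $G$ act on a free $\ZZ_{(p)}$-module $Y$ of rank $k$ with kernel $G_0$. Let $c$ be the number of nontrivial irreducible summands of $\QQ\otimes Y$, counted with multiplicity. Then $\rk(G/G_0)\le c$, and both the invariants and the coinvariants of $Y/pY$ have dimension at most $k-(p-2)c$.
\end{lemma}

\begin{proof}
A nontrivial irreducible rational representation of $G$ has dimension $p-1$, and its kernel has index $p$. This gives the first assertion. Filter $Y$ by pure submodules whose quotients are rationally irreducible. There are $k-(p-1)c$ trivial quotients of rank one. The other $c$ quotients are free of rank one over the discrete valuation ring $\ZZ_{(p)}[\omega]$, where $\omega$ is a primitive $p$-th root of unity. Modulo $p$, each quotient has one-dimensional invariants and coinvariants. The second assertion follows because taking invariants is left exact and taking coinvariants is right exact.
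\end{proof}

\begin{theorem}\label{thm:rank}
Let $X$ be a finite-dimensional, free $G$-CW complex such that $H^*(X;\ZZ_{(p)})$ is an exterior algebra on $k$ generators of admissible degrees. Let $c$ be the number of nontrivial irreducible summands of $\bigoplus_{0<n\le M}H^n(X;\QQ)$. Then
\[
r\le k-(p-3)c\le k .
\]
\end{theorem}

\begin{proof}
The lattice $Y=\bigoplus_{0<n\le M}H^n(X;\ZZ_{(p)})$ has rank $k$ and generates the cohomology ring. Let $G_0$ be the kernel of the action on $Y$. We claim that the rank of $G_0$ is at most the dimension of the coinvariants of $G$ on $V=Y/pY$. By Lemma~\ref{lem:lattice}, this implies $r\le k-(p-2)c+c$.

To prove the claim, we may assume that $G_0$ is nontrivial and apply Section~\ref{sec:equations} to $G_0$. An element $g\in G$ acts on $C$ as a unital automorphism of complexes of $\FF_pG_0$-modules. So it acts on the triangles \eqref{eq:triangle}, and $\kappa(gv)=g\kappa(v)$. Over $F^j$, the class $\kappa(v)$ for $v\in V_j$ is a polynomial multiple of the unit, and hence it is fixed by $g$. Therefore
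\[
\kappa(gv-v)=0\qquad\text{in }H^*(G_0;T_{j-1}\otimes F^j).
\]
Thus we can choose a system of equations that vanishes on the span of all elements $gv-v$. Its ideal is generated by as many homogeneous elements as the dimension of the coinvariants. Since no nontrivial element of $G_0$ has a fixed point, the claim follows from Theorem~\ref{thm:equations}.
\end{proof}

\begin{example}\label{ex:admissible}
Suppose that $M<2m$ and $M-m\le p-3$. Then $t\le(M-m)/2+1\le(p-1)/2$. Since $(M-m)/(p-1)<1$ and $m$ is odd, condition~\ref{adm3} just says that no number $2p^j$ lies between $m$ and $M$.

If $M<2m$ and $p\ge(M+5)/2$, then $M-m\le(M-1)/2\le p-3$. In this case $2p>M$, and $2$ does not lie between $m$ and $M$ because $m=1$ forces $M=1$. So the degrees are admissible.

For odd $n\ge3$ and $p\ge5$, we obtain the rank conjecture for $(S^n)^a\times(S^{n+2})^b$ for all $a$ and $b$, unless $(n+1)/2$ is a power of $p$.
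\end{example}

Circles can be removed by passing to the universal cover.

\begin{corollary}\label{cor:circles}
Let $n_1,\dots,n_k\ge3$ be admissible. If $X\simeq(S^1)^a\times S^{n_1}\times\dots\times S^{n_k}$ is a finite-dimensional, free $G$-CW complex, then $r\le a+k$.
\end{corollary}

\begin{proof}
The group $\pi=\pi_1(X/G)$ is an extension of $G$ by $Y=\ZZ^a$. It acts freely on the universal cover of $X$, which is finite-dimensional and homotopy equivalent to $S^{n_1}\times\dots\times S^{n_k}$. By Theorem~\ref{thm:rank}, it suffices to find an elementary abelian $p$-subgroup of $\pi$ of rank at least $r-a$.

Let $G_0$ be the kernel of the action of $G$ on $Y$, and let $\pi'\subset\pi$ be its preimage. The commutator pairing $G_0\times G_0\to Y$ of this central extension is bilinear. It vanishes since $Y$ is torsion-free, so $\pi'$ is abelian. Taking $p$-th powers of lifts defines a homomorphism $G_0\to Y/pY$. Its image is $G$-invariant, because conjugation in $\pi$ changes an element of $\pi'$ only by an element of $Y$. Its kernel is isomorphic to the torsion subgroup of $\pi'$. By Lemma~\ref{lem:lattice} for $\ZZ_{(p)}\otimes Y$, this kernel has rank at least
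\[
(r-c)-(a-(p-2)c)\ge r-a .\qedhere
\]
\end{proof}

\begin{remark}\label{rem:limits}
Each condition in Definition~\ref{def:admissible} has its own role.

Condition~\ref{adm1} ensures that the differential of a generator involves no products of generators. This is needed to define the equations from the triangles \eqref{eq:triangle}. It is needed again in Proposition~\ref{prop:fixed}, where it makes the generators transgressive for every subgroup of order $p$.

Condition~\ref{adm2} keeps the weights in Lemma~\ref{lem:retraction} and Proposition~\ref{prop:lowdegree} below $p(p-1)$.

Condition~\ref{adm3} keeps the Steenrod operations that we have to control below the degrees in which products of $p$ generators appear. From there on, the exterior powers of $V$ are no longer natural summands of its tensor powers, and the proof of Proposition~\ref{prop:lowdegree} breaks down.
\end{remark}

None of these steps depends on $k$. This suggests the following strengthening of Hanke's theorem, which Theorem~\ref{mthm:A} confirms for odd dimensions that differ by a factor less than two.

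\begin{question}
Is there, for every $M$, a bound $p_0(M)$ such that the rank conjecture holds at all primes $p\ge p_0(M)$ for all products of spheres of dimension at most $M$?
\end{question}

\end{document}
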